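\documentclass[peerreview]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{proposition}[thm]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\val}{\mathrm{val}}

\begin{document}

\title{Guessing Under State Uncertainty: Cutoff Rates and Error Exponents Are Not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A key is sent through a memoryless channel whose state sequence is known only to lie in a given set. A guesser who sees the output must find both. The largest rate of keys and states at which the $\rho$th guessing moment can be kept subexponential is the symmetric point of Arikan's multiaccess cutoff region, for which only a multi-letter formula is known. It is shown that, for every rational $\rho>0$, no algorithm approximates this rate to within one bit. The same is shown for the exponent of the probability that the first guess is wrong, both for two-user multiaccess channels and for compound channels with just two members. None of these quantities therefore has a computable single-letter characterization. The proofs rest on a rigidity theorem: one additive constraint on pairs of codewords can force a large code to encode a system of permutations of its coordinates.
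\end{abstract}

\section{Introduction}

Let a key be drawn uniformly from a set of $n$-strings and observed through a discrete memoryless channel. A guesser who sees the output tries one key after another until she is told that she is right (\cite{Massey}, \cite{Arikan96}). If she knows the channel, the $\rho$th moment of the number of guesses can be kept subexponential at key rates up to $E_0(\rho)/\rho$, and no further. Here $E_0$ is Gallager's function, which is found by an optimization over single letters.

Our aim is to decide whether such a description survives when the guesser is uncertain about the channel. We show that it does not.

For motivation, suppose that Alice's key leaks to Eve through a device whose behavior at each instant depends on a state. Bob supplies the state sequence, and Eve knows only the set from which he takes it. How large can the two sets be if Eve is to recover the key and the state sequence with little effort? Read constructively, the same question asks how fast two users can transmit to a receiver that searches for their messages.

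Sundaresan \cite{Sundaresan} studied guessing when the source is known only to belong to a family. He showed that the min-sup redundancy is, up to a small term, the $L_\alpha$-radius of the family, where $\alpha=1/(1+\rho)$. For arbitrarily varying sources he identified the center of the family whose state sequences form a type class. Our question concerns the best among all sets of state sequences of a given size.

This extremal problem goes back to the origin of the subject. Arikan introduced a region of rate pairs achievable by sequential decoding on a multiaccess channel \cite{Arikan88}, and proved the converse with his guessing inequality \cite{Arikan96}. The region is a union over all block lengths, and a single-letter characterization was left open. The reliability function of the multiaccess channel is also unknown in general. Lower bounds appear in \cite{SW}, \cite{Gallager}, \cite{LH}, and \cite{NAP1}, and upper bounds in \cite{Haroutunian} and \cite{NAP2}. In contrast, the capacity region \cite{Ahlswede} has a single-letter formula, as does the capacity of a compound channel \cite{BBT}.

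We prove that the multiaccess cutoff region and the multiaccess reliability function are not computable. We prove the same for the reliability function of a compound channel with two members, which is the smallest uncertainty set that is not a single source. All our channels are memoryless, with finite alphabets and rational transition probabilities.

Earlier results of this kind concern other models. Elkouss and P\'erez-Garc\'ia \cite{EP} treat channels with memory, and Li \cite{Li} treats the solvability of networks. Boche and Deppe \cite{BD} show that the reliability function is not computable from transition probabilities given as computable real numbers. In that model one cannot test whether a probability is zero, an obstacle that is absent for rational data.

Our source of undecidability is a theorem of Bowen, Chapman, Lubotzky, and Vidick (\cite{AL1}, \cite{AL2}) on fixed points of products of permutations, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}. Our contribution is to show that good codes are forced to contain such permutations. Suppose that each codeword carries two sign vectors $\xi$ and $\xi'$, and that $\xi$ has nearly full entropy. If the inner product of the $\xi'$ parts of any two codewords is close to that of their $\xi$ parts, then $\xi'$ must be close to a fixed signed rearrangement of $\xi$. A guessing moment or an error exponent is sensitive to exponentially rare pairs of codewords, so a channel can impose this constraint.

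The paper is organized as follows. Section \ref{moments} relates guessing under state uncertainty to Arikan's formula. Section \ref{statement} states the main theorems and the undecidable problem that we use. Section \ref{rigidity} proves the rigidity theorem. Section \ref{two} applies it to an uncertainty set with two sources, and Section \ref{avs} to state uncertainty. Section \ref{conclusion} contains concluding remarks.

\section{Guessing moments under state uncertainty}
\label{moments}

Alphabets are finite, logarithms are to base 2, and $[M]=\{1,\ldots,M\}$. Let $\rho>0$ and $\alpha=1/(1+\rho)$. A guessing list with side information assigns to each $y$ a bijection $G(\cdot,y)$ from a set $\mathbb{M}$ onto $[|\mathbb{M}|]$. For a joint probability mass function (PMF) $P$, Arikan's theorem \cite{Arikan96} states that
\begin{equation}
\label{arikan}
\frac{h(P)}{(1+\ln|\mathbb{M}|)^{\rho}}\le \min_G \E[G^\rho]\le h(P),
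\qquad h(P)=\sum_y\Big(\sum_{m}P(m,y)^\alpha\Big)^{1+\rho}.
\end{equation}

Let $W(y\mid x,s)$ be a channel with input alphabets $\mathbb{A}$ and $\mathbb{S}$. A \emph{code} of length $n$ and rate $R$ has $M=\lceil 2^{nR}\rceil$ keys and $M$ states. It assigns a string in $\mathbb{A}^n$ to each key and a string in $\mathbb{S}^n$ to each state. The key is uniform, and the guesser seeks the pair (key, state) given the output of $W^n$. Each state thus defines a source, and these $M$ sources form an uncertainty set $\mathbb{T}$. Put
\[
V=\min_G\max_{P\in\mathbb{T}}\E_P[G^\rho].
\]

\begin{definition}
The cutoff rate $R_\rho(W)$ is the supremum of the rates $R$ at which there are codes, of lengths tending to infinity, with $\log V=o(n)$.
\end{definition}

By (\ref{arikan}) and the min-sup theorem of \cite{Sundaresan}, the condition $\log V=o(n)$ says that the $L_\alpha$-radius of $\mathbb{T}$ and the largest conditional R\'enyi entropy in $\mathbb{T}$ are both $o(n)$.

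For independent random strings $X\in\mathbb{A}^n$ and $S\in\mathbb{S}^n$, write $U_y=W^n(y\mid X,S)^\alpha$ and
\[
F_1=\sum_y \E_S(\E_X U_y)^{1+\rho},\quad
F_2=\sum_y \E_X(\E_S U_y)^{1+\rho},\quad
F_3=\sum_y (\E U_y)^{1+\rho}.
\]
Arikan's region is the closure of the set of pairs $(R_1,R_2)$ for which $2^{n\rho R_1}F_1$, $2^{n\rho R_2}F_2$, and $2^{n\rho(R_1+R_2)}F_3$ are all at most 1 for some $n,X,S$. The next result identifies $R_\rho(W)$ as its symmetric point. The converse part is from \cite{Arikan96}.

\begin{proposition}[Multi-letter formula]
\label{formula}
\begin{equation}
\label{multi}
R_\rho(W)=\sup_{n,X,S}\ \frac{1}{n\rho}\min\Big\{-\log F_1,\,-\log F_2,\,-\tfrac12\log F_3\Big\}.
\end{equation}
At every smaller rate there are codes, of lengths tending to infinity, for which $V$ is bounded.
\end{proposition}

\begin{proof}
Given a code, make the state uniform and let $X,S$ be the transmitted strings. Apply (\ref{arikan}) three times: with the state revealed, with the key revealed, and with neither revealed. This gives
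\[
V\ge(1+2\ln M)^{-\rho}\max\{M^\rho F_1,\ M^\rho F_2,\ M^{2\rho}F_3\},
\]
so $R_\rho(W)$ is at most the right side of (\ref{multi}).

In the other direction, draw $M$ key strings and $2M$ state strings as independent copies of $X$ and $S$. Rosenthal's inequality \cite{Rosenthal} states that, for independent nonnegative $Y_i$ and $p\ge1$,
\[
\E\Big(\sum_i Y_i\Big)^p\le C_p\Big[\Big(\sum_i\E Y_i\Big)^p+\sum_i\E Y_i^p\Big].
\]
Apply it with $p=1+\rho$ to the upper bound in (\ref{arikan}), first in the sum over keys and then in the sum over states. The optimal moment for a uniform state, averaged over codes, is then at most a constant times
\[
1+M^\rho F_1+M^\rho F_2+M^{2\rho}F_3 .
\]
Keeping the better half of the states bounds $V$ by twice this amount. Each $F_j$ is multiplicative under independent repetition of $(X,S)$, and the result follows.
\end{proof}

We also recall the union bound (\cite{SW}, \cite{Gallager}). If the $F_j$ are evaluated at $\rho=1$, then some code and list satisfy, for a uniform key and state,
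\begin{equation}
\label{union}
\Pr\{G>1\}\le MF_1+MF_2+M^2F_3 .
\end{equation}

\section{Problem statement and main results}
\label{statement}

Besides the moments, we study the probability that the first guess is wrong.

\begin{definition}
For a two-input channel $W$, with uniform key and state, let
\[
E(R;W)=\limsup_{n}\ -\frac1n\log\min_{\mathrm{code},\,G}\Pr\{G>1\}.
\]
For two single-input channels $W_0,W_1$ on common alphabets, let a code consist of $\lceil2^{nR}\rceil$ key strings, and let $P_i$ be the joint PMF of a uniform key and the output of $W_i^n$. Put
\[
E(R;W_0,W_1)=\limsup_{n}\ -\frac1n\log\min_{\mathrm{code},\,G}\ \max_{i=0,1}P_i\{G>1\}.
\]
\end{definition}

These are the usual reliability functions, under average error probability, of the multiaccess channel at $(R,R)$ and of the compound channel at $R$. In the following theorems the input to an algorithm consists of the transition probabilities and, where relevant, the rate, all given as rational numbers.

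\begin{thm}[Cutoff rate]
\label{main1}
Fix a rational $\rho>0$. No algorithm approximates $R_\rho(W)$ to within one bit for every $W$.
\end{thm}

\begin{thm}[Reliability functions]
\label{main2}
No algorithm approximates either of the following to within one bit on all inputs for which it is finite:
\begin{enumerate}
\item $E(R;W_0,W_1)$;
\item $E(R;W)$.
\end{enumerate}
\end{thm}

The proofs are in Sections \ref{two} and \ref{avs}.

\emph{Remarks}: 1) The theorems exclude every characterization that can be evaluated numerically. This includes nested maxima and minima of continuous information measures over any computable number of channel uses, with auxiliary alphabets of computably bounded size. In this sense the question left open in \cite{Arikan96} has a negative answer.

2) For fixed $n$, the optimization in (\ref{multi}) can be carried out to any accuracy. The block length needed to come within half a bit of the supremum is therefore not bounded by any computable function of $W$.

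We now describe the problem from which we reduce. A \emph{test} consists of a finite set $\mathbb{G}$ of generators, a finite set $\Omega$ of words in the generators and their inverses, and a rational-valued function $D:\{0,1\}^\Omega\to[0,1]$. Let $\sigma=(\sigma_g:g\in\mathbb{G})$ be permutations of $[N]$. For $w=g_1^{e_1}\cdots g_l^{e_l}$ with $e_t=\pm1$, write $|w|=l$ and $w(\sigma)=\sigma_{g_1}^{e_1}\circ\cdots\circ\sigma_{g_l}^{e_l}$. Define
\[
\val(\sigma)=\frac1N\sum_{i=1}^N D\big((1\{w(\sigma)(i)=i\})_{w\in\Omega}\big),
\qquad \val=\sup_{N,\sigma}\val(\sigma).
\]
A subgroup test in the sense of \cite{AL1} takes this form once its challenges are averaged, and $\val$ is its \emph{sofic value}.

\begin{thm}[Bowen, Chapman, Lubotzky, and Vidick \cite{AL1}, \cite{AL2}]
\label{AL}
No algorithm, given a test and a rational $\theta>0$, approximates $\val$ to within $\theta$.
\end{thm}

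An \emph{instance} is a test together with rationals $\tau\in[0,1]$ and $\theta\in(0,1)$. Call it \emph{high} if $\val\ge\tau+\theta$ and \emph{low} if $\val\le\tau-\theta$. No algorithm that halts on all instances can separate the high ones from the low ones. Otherwise, running it for $\tau=0,\theta,2\theta,\ldots$ would locate $\val$ to within $2\theta$.

\section{Permutations from a constraint on pairs}
\label{rigidity}

Fix an instance. The letter $C$ denotes constants that can be computed from the instance and that depend on nothing else. Its value may change from line to line.

\subsection{The alphabet}

Let $q$ be a power of two with $|\Omega|/q\le\theta/4$. Each word $w=g_1^{e_1}\cdots g_l^{e_l}$ in $\Omega$ has \emph{tracks} $(w,0),\ldots,(w,l)$. For each $t\in[l]$, join $(w,t-1)$ and $(w,t)$ by a \emph{link} of color $g_t$. Its tail is $(w,t-1)$ and its head is $(w,t)$ if $e_t=1$. The two are interchanged if $e_t=-1$.

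A letter $x$ of the alphabet $\X$ consists of
\begin{itemize}
\item signs $\xi_g,\xi'_g\in\{-1,1\}$ and digits $u_g,u'_g\in[4]$ for each $g\in\mathbb{G}$;
\item a symbol $p_{w,t}\in[q]$ for each track.
\end{itemize}
The \emph{base} of $x$ is $z(x)=((\xi_g,u_g)_{g},(p_{w,0})_{w})$. It ranges over a set $\Z$ whose size is a power of two.

For each $g$, form the two tuples
\[
\big(g,\ u_g,\ \text{symbols on the tails of the links of color }g\big),
\]
\[
\big(g,\ u'_g,\ \text{symbols on the heads of the links of color }g\big),
\]
listing the links in the same order. Assign distinct powers $1,2,4,\ldots$ to all possible tuples, and let $a_g$ and $a'_g$ be the numbers assigned to these two. A nonzero difference of two powers of two determines both of them, and their sum determines the unordered pair. Hence, for a given sign $\chi$,
\begin{equation}
\label{sidon}
\text{a nonzero value of }a_g-\chi a'_{g'}\text{ leaves at most two possibilities for }u_g .
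\end{equation}
This holds whether or not $a_g$ and $a'_{g'}$ come from the same letter. The value zero forces $\chi=1$ and $a_g=a'_{g'}$.

We mark the components of a second letter $x^*$ with stars. Define
\begin{align*}
b_1(x,x^*)&=\sum_g\big(\xi'_g\xi'^*_g-\xi_g\xi^*_g\big),\\
b_2(x,x^*)&=\sum_g\big(a_g\xi^*_g-a'_g\xi'^*_g+a^*_g\xi_g-a'^*_g\xi'_g\big),\\
D(x)&=D\big((1\{p_{w,|w|}=p_{w,0}\})_{w\in\Omega}\big).
\end{align*}
Both $b_1$ and $b_2$ are symmetric and integer-valued. On $n$-strings, $z$ acts letter by letter, while real-valued functions such as $b_1,b_2,D$ are summed over positions. Each component of a string is regarded as a function on $[n]$.

\subsection{From permutations to codes}

\begin{proposition}
\label{direct}
If the instance is high, there is an $N$ with the following property. For every sufficiently large multiple $n$ of $N$ there are sets $A\subset B\subset\X^n$ such that
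\begin{enumerate}
\item $z$ maps $B$ bijectively onto $\Z^n$, and $|A|\ge|B|/2$;
\item $b_1=b_2=0$ on $B\times B$;
\item $D\ge\tau n$ on $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose permutations $\sigma$ of $[N]$ with $\val(\sigma)>\tau+\theta/2$, and let them act on $[n]$ as on $n/N$ disjoint copies of $[N]$. Each base string extends uniquely to a string that satisfies $\xi'_g=\xi_g\circ\sigma_g$, $u'_g=u_g\circ\sigma_g$, and
\begin{equation}
\label{link}
p_{\mathrm{head}}=p_{\mathrm{tail}}\circ\sigma_g\quad\text{for every link of color }g .
\end{equation}
Let $B$ be the set of these extensions. On $B$ we also have $a'_g=a_g\circ\sigma_g$, which gives 2).

Equation (\ref{link}) yields $p_{w,|w|}=p_{w,0}\circ w(\sigma)$. For a uniform base string, the indicators in $D(x_i)$ therefore equal the indicators $1\{w(\sigma)(i)=i\}$, except with probability at most $|\Omega|/q$. So the mean of $D/n$ exceeds $\tau+\theta/4$. The copies of $[N]$ contribute independently, and by the law of large numbers $A=\{x\in B:D(x)\ge\tau n\}$ contains at least half of $B$ for large $n$.
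\end{proof}

\subsection{From codes to permutations}

We use Marton's inequality \cite{Marton} in the following form. If a random string $Z\in\Z^n$ has $H(Z)\ge n(\log|\Z|-\delta)$, it can be coupled with a uniform $\tilde Z\in\Z^n$ so that their expected Hamming distance is at most $n\sqrt\delta$.

We write $\E_{\mathrm{ind}}$ for expectation when two random strings are made independent.

\begin{thm}[Rigidity]
\label{rigid}
One can compute from the instance a rational $\delta\in(0,1)$ with the following property. Let $\kappa\ge1/\delta$ be an integer and let $b=\kappa b_1+b_2$. Suppose that random strings $X,X^*\in\X^n$ satisfy
\begin{equation}
\label{hyp1}
\min\{H(z(X)),\,H(z(X^*))\}\ge n(\log|\Z|-\delta),
\end{equation}
and that under every coupling of their laws
\begin{equation}
\label{hyp2}
\E\, b(X,X^*)-\E_{\mathrm{ind}}\,b(X,X^*)\le\delta n .
\end{equation}
Then $\E D(X)\le(\val+\theta/2)n$.
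\end{thm}

\begin{proof}
Let $\delta\in(0,1)$, to be fixed at the end. Put $J=\mathbb{G}\times[n]$, and call $g$ the color of $(g,i)$. We regard $\xi,\xi',u,a,a'$ and their starred versions as random vectors indexed by $J$. By (\ref{hyp1}) we may attach to $X$ a uniform base string as in Marton's inequality, and likewise to $X^*$. Their components are marked with tildes.

\emph{Step 1: The primed signs are nearly linear in the unprimed signs.}
Since $|b_2|\le Cn$ and $\kappa\ge1/\delta$, (\ref{hyp2}) gives
\begin{equation}
\label{b1}
\E b_1-\E_{\mathrm{ind}}b_1\le C\delta n
\end{equation}
under every coupling. Take $r\in(0,1)$ and $\omega\in\{-1,1\}^J$. Let the pairs $(\tilde\xi_j,\tilde\xi^*_j)$ be independent, with $\E[\tilde\xi_j\tilde\xi_j^*]=r\omega_j$. Draw $X$ from its conditional law given $\tilde\xi$ and, independently, $X^*$ from its conditional law given $\tilde\xi^*$.

Let $f_k(T)=\E[\xi'_k\prod_{j\in T}\tilde\xi_j]$ for $T\subset J$. These are the Fourier coefficients of $\E[\xi'_k\mid\tilde\xi]$, so $\sum_T f_k(T)^2\le1$. Define $f_k^*$ in the same way. Then
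\[
\E[\xi'_k\xi'^*_k]=\sum_{T\subset J}f_k(T)f^*_k(T)\prod_{j\in T}(r\omega_j).
\]
The term $T=\emptyset$ is the value under independence. The terms with $|T|\ge2$ contribute at most $r^2$ in absolute value. Write $\Phi_{kj}=f_k(\{j\})$ and $\Phi^*_{kj}=f^*_k(\{j\})$. Replacing $\langle\xi,\xi^*\rangle$ by $\langle\tilde\xi,\tilde\xi^*\rangle$ changes its expectation by at most $C\sqrt\delta\,n$, so (\ref{b1}) yields
\[
r\sum_j\omega_j\Big(\sum_k\Phi_{kj}\Phi^*_{kj}-1\Big)\le C(\sqrt\delta+r^2)n .
\]
The matrices $\Phi,\Phi^*$ do not depend on $r$ or $\omega$. Choosing $r=\delta^{1/4}$ and the best $\omega$, we get
\begin{equation}
\label{columns}
\sum_j\Big|1-\sum_k\Phi_{kj}\Phi^*_{kj}\Big|\le C\delta^{1/4}n .
\end{equation}

\emph{Step 2: The linear map is nearly a signed permutation.}
The argument for a single row is a weak form of the theorem of Friedgut, Kalai, and Naor \cite{FKN}. The rows $\Phi_k,\Phi_k^*$ have Euclidean norm at most 1. Let $\gamma_k=1-\langle\Phi_k,\Phi_k^*\rangle\in[0,2]$. Then
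\[
\sum_k\gamma_k\le C\delta^{1/4}n,\qquad
\|\Phi_k-\Phi_k^*\|^2\le2\gamma_k,\qquad
1-\|\Phi_k\|^2\le2\gamma_k ,
\]
where the first bound follows from (\ref{columns}).

Fix $k$ and put $Y=\sum_j\Phi_{kj}\tilde\xi_j$. We have $\E(Y-\xi'_k)^2=1-\|\Phi_k\|^2$ and $\E Y^6\le15$. Since $(\xi'_k)^2=1$, the Cauchy--Schwarz inequality gives
\[
2\Big(\|\Phi_k\|^4-\sum_j\Phi_{kj}^4\Big)=\mathrm{Var}(Y^2)\le\E(Y^2-1)^2
\le\E\big[|Y-\xi'_k|(1+|Y|)^3\big]\le C\sqrt{\gamma_k}.
\]
Hence $\max_j\Phi_{kj}^2\ge\sum_j\Phi_{kj}^4\ge1-C\sqrt{\gamma_k}$. Let $\pi(k)$ be a maximizing index and $\chi_k\in\{-1,1\}$ the sign of that entry. Both $\Phi_k$ and $\Phi^*_k$ are within $C\gamma_k^{1/4}$ of $\chi_k$ times the unit vector at $\pi(k)$. Consequently each of
\[
\Pr\{\xi'_k\ne\chi_k\tilde\xi_{\pi(k)}\},\qquad
\Pr\{\xi'^*_k\ne\chi_k\tilde\xi^*_{\pi(k)}\},\qquad
\sum_j\big|\Phi_{kj}\Phi^*_{kj}-1\{j=\pi(k)\}\big|
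\]
is at most $C\gamma_k^{1/4}$.

By concavity, $\sum_k\gamma_k^{1/4}\le C\delta^{1/16}n$. Together with (\ref{columns}), this shows that
\[
\sum_j\big|1-|\pi^{-1}(j)|\big|\le C\delta^{1/16}n .
\]
We can therefore make $\pi$ a bijection of $J$ by changing at most $C\delta^{1/16}n$ of its values. After this change,
\begin{equation}
\label{signs}
\sum_k\Big(\Pr\{\xi'_k\ne\chi_k\xi_{\pi(k)}\}+\Pr\{\xi'^*_k\ne\chi_k\xi^*_{\pi(k)}\}\Big)\le C\delta^{1/16}n .
\end{equation}
This bound involves only the two marginal laws, so it holds under every coupling.

\emph{Step 3: The same permutation carries $a$ to $a'$.}
Define an integer vector $v$ by $v_{\pi(k)}=a_{\pi(k)}-\chi_ka'_k$, and define $v^*$ likewise. By (\ref{signs}), under every coupling,
\begin{equation}
\label{b2}
\big|\E b_2-\E\langle v,\tilde\xi^*\rangle-\E\langle v^*,\xi\rangle\big|\le C\delta^{1/16}n .
\end{equation}

We now construct a second coupling. Put $\Xi=(\xi,\xi')$ and order $J$. Let $\mu_j$ be an integer median of the conditional law of $v_j$ given $\Xi$ and the earlier coordinates of $v$. Set $\tilde\xi_j^*=\mathrm{sign}(v_j-\mu_j)$. Break ties with fresh randomness, so that $\tilde\xi_j^*$ is conditionally unbiased. Then $\tilde\xi^*$ is uniform and independent of $\Xi$, and
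\[
\E\langle v,\tilde\xi^*\rangle=\sum_j\E|v_j-\mu_j|\ge\sum_j\Pr\{v_j\ne\mu_j\}.
\]
Draw $X^*$ from its conditional law given $\tilde\xi^*$, using fresh randomness again.

In this coupling $X^*$ is independent of $\Xi$. Thus $b_1$ and $\langle v^*,\xi\rangle$ have the same expectations as under independence. Since $\E_{\mathrm{ind}}\langle v,\tilde\xi^*\rangle=0$, (\ref{hyp2}) and (\ref{b2}) give
\[
\sum_j\Pr\{v_j\ne\mu_j\}\le C\delta^{1/16}n .
\]

By Fano's inequality, a variable with at most $C$ values that is predicted with error probability $P$ has conditional entropy at most $C\sqrt P$. The chain rule, the last display, and (\ref{signs}) therefore give
\[
H(v\mid\Xi)+H(\xi'\mid\xi)\le C\delta^{1/32}n .
\]
From (\ref{hyp1}) and (\ref{sidon}) we now obtain
\begin{align*}
2|J|-\delta n\le H(u\mid\xi)
&\le H(\xi'\mid\xi)+H(v\mid\Xi)+\sum_jH(u_j\mid v_j)\\
&\le C\delta^{1/32}n+\sum_j\big(2-\Pr\{v_j\ne0\}\big).
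\end{align*}
It follows that
\begin{equation}
\label{labels}
\sum_k\Pr\{a'_k\ne a_{\pi(k)}\}\le C\delta^{1/32}n .
\end{equation}

\emph{Step 4: Evaluation of the test.}
If $k$ and $\pi(k)$ have different colors, the corresponding term of (\ref{labels}) equals 1. So $\pi$ preserves color at all but $C\delta^{1/32}n$ indices. Its color-preserving part extends to permutations $\sigma_g$ of $[n]$, which are not random.

By (\ref{labels}), each relation (\ref{link}) fails at an expected number of positions that is at most $C\delta^{1/32}n$. Composition with a permutation preserves Hamming distance. Hence $p_{w,|w|}$ is within expected distance $C\delta^{1/32}n$ of $\tilde p_{w,0}\circ w(\sigma)$, and $p_{w,0}$ is within that distance of $\tilde p_{w,0}$. Since $\tilde p_{w,0}$ is uniform, we conclude as in Proposition \ref{direct} that
\[
\frac1n\E D(X)\le\val(\sigma)+\frac{|\Omega|}{q}+C\delta^{1/32}.
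\]
Choose $\delta$ so that the last term is at most $\theta/4$.
\end{proof}

When the two laws coincide, the next lemma lets us deduce (\ref{hyp2}) from an upper bound on $b$ alone.

\begin{lemma}
\label{mean}
If $X$ and $X^*$ have the same law and $H(z(X))\ge n(\log|\Z|-\delta')$, then
\[
\E_{\mathrm{ind}}\,b\ge-C\big(1/\kappa+\kappa\sqrt{\delta'}\big)n .
\]
\end{lemma}

\begin{proof}
We have
\[
\E_{\mathrm{ind}}\,b=\big(\kappa\|\E\xi'\|^2-2\langle\E a',\E\xi'\rangle\big)
-\big(\kappa\|\E\xi\|^2-2\langle\E a,\E\xi\rangle\big).
\]
The first bracket is at least $-\|\E a'\|^2/\kappa\ge-Cn/\kappa$. The second is at most $C\kappa\sqrt{\delta'}\,n$, because Marton's inequality gives $\|\E\xi\|^2\le\|\E\xi\|_1\le C\sqrt{\delta'}\,n$.
\end{proof}

\section{An uncertainty set with two sources}
\label{two}

In this section we prove part 1) of Theorem \ref{main2}. One channel enforces the entropy condition (\ref{hyp1}), and the other enforces a bound on $b$.

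\subsection{The channels}

Take $\delta$ from Theorem \ref{rigid}, and put $\eta=\delta/8$ and $\gamma=\eta\theta/4$. Choose $\kappa\ge1/\delta$ and then a rational $\delta'\in(0,\delta]$ so that the lower bound in Lemma \ref{mean} is at least $-\gamma n$. Define the symmetric function
\[
c(x,x^*)=b(x,x^*)+\eta\big(2\tau-D(x)-D(x^*)\big),\qquad x,x^*\in\X .
\]

Let $L_1\ge4|\X|$ be a power of two, and set $R=\log(|\Z|L_1)-\delta'/2$. Choose an integer $\lambda\ge(4R+9)/\gamma$ such that $\lambda c$ is integer-valued, and put $\Lambda=2^{\lambda\max|c|}$. Finally choose an integer $L_2\ge\max\{\Lambda^2|\X|L_1,\,2^{3R+9}\}$, and set
\[
\varepsilon=\frac{1}{\Lambda|\X|L_1L_2},\qquad\beta=-\log\varepsilon .
\]

An input letter is a triple $\bar x=(x,d_1,d_2)\in\X\times[L_1]\times[L_2]$. We call $x$ its \emph{core}, and use the same word for strings.
\begin{itemize}
\item $W_0$ outputs $(z(x),d_1)$.
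\item $W_1$ outputs the unordered pair $\{\bar x,\bar x^*\}$ with probability $\varepsilon2^{\lambda c(x,x^*)}$, for each input letter $\bar x^*$, including $\bar x$. With the remaining probability it outputs a symbol reserved for $\bar x$.
\end{itemize}
The two channels use disjoint sets of outputs. Under $W_1^n$, two distinct keys with cores $x,x^*$ produce a common output string, each with probability $\varepsilon^n2^{\lambda c(x,x^*)}$. Therefore every list satisfies
\begin{equation}
\label{pair}
P_1\{G>1\}\ge M^{-1}\varepsilon^n2^{\lambda c(x,x^*)} .
\end{equation}
In particular $E(R;W_0,W_1)$ is finite.

\subsection{The two bounds}

\begin{proposition}
\label{gap1}
If the instance is high, then $E(R;W_0,W_1)\ge\beta-3R-5$. If it is low, then $E(R;W_0,W_1)\le\beta-3R-8$.
\end{proposition}

\begin{proof}
Let the instance be high, and take $n$ and $A$ from Proposition \ref{direct}, so that $c\le0$ on $A\times A$. For large $n$ we have $M\le|A|L_1^n$. Give the keys distinct elements of $A\times[L_1]^n$. There are then no errors under $W_0$.

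Let $\nu=n(R+2)/\log L_2$. At most a fraction $2^nL_2^{-\nu}=2^{-n(R+1)}$ of $[L_2]^n$ agrees with a given string in more than $\nu$ positions. Since $M\le2^{n(R+1)}$, we can choose the third components greedily so that any two agree in at most $\nu$ positions.

Under $W_1$, the Bhattacharyya coefficient of two distinct letters is $\varepsilon2^{\lambda c}$. That of two equal letters is 1, which is larger by a factor of at most $\Lambda/\varepsilon\le L_2^2$. The union bound gives
\[
P_1\{G>1\}\le M\varepsilon^nL_2^{2\nu}\le\varepsilon^n2^{(3R+5)n}.
\]

Now let the instance be low. Suppose that for arbitrarily large $n$ some code has both error probabilities at most $\varepsilon^n2^{(3R+8)n}$, which is at most $1/2$. Let $A$ be the set of cores used by at least two keys. By (\ref{pair}), $\lambda c\le(4R+9)n$ on all of $A\times A$, diagonal included. Thus $c\le\gamma n$ there.

Under $W_0$, at least $M/2$ keys are guessed correctly at the first attempt, and these keys have distinct outputs. At most $|\X|^n\le M/4$ keys have cores outside $A$. Hence, for large $n$,
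\[
|z(A)|\ge\frac{M}{4L_1^n}\ge|\Z|^n2^{-\delta'n}.
\]
Let $X$ take values in $A$ with $z(X)$ uniform on $z(A)$, and let $X^*$ have the same law. Lemma \ref{mean} gives $\E_{\mathrm{ind}}b\ge-\gamma n$, while $b\le(\gamma+2\eta)n$ on $A\times A$. Since $2\gamma+2\eta\le\delta$, Theorem \ref{rigid} applies and gives $\E D(X)\le(\tau-\theta/2)n$. Therefore
\[
\E_{\mathrm{ind}}\,c\ge(\eta\theta-\gamma)n=3\gamma n,
\]
which contradicts $c\le\gamma n$.
\end{proof}

The channels and the rate are rational and can be computed from the instance. An approximation of $E(R;W_0,W_1)$ to within one bit would separate high instances from low ones. This proves part 1) of Theorem \ref{main2}.

\section{Arbitrarily varying side information}
\label{avs}

We now prove Theorem \ref{main1} and part 2) of Theorem \ref{main2} together. We refer to them as the \emph{moment case} and the \emph{error case}. In the error case we set $\rho=1$.

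\subsection{The channel}

Take $\delta$ from Theorem \ref{rigid}, and let $\kappa=\lceil1/\delta\rceil$. Let $\Delta$ be a common denominator of $\tau$ and the values of $D$. Choose $\eta$ with $0<\eta\le\min\{1,\rho\delta/3\}$ and $2^{\eta/\Delta}$ rational, and then a rational $\gamma\in(0,\eta\theta/10]$. Put $t_0=\log(4|\X|^2)$, and choose an integer
\[
\lambda\ge2\big((1+\rho)t_0+2\big)/\delta .
\]
For letters $x,x^*$ define
\[
c_1=\lambda b(x,x^*)+\eta(\tau-D(x)),\qquad
c_2=-\lambda b(x,x^*)+\eta(\tau-D(x)).
\]
Let $\Lambda$ be the largest value of $2^{|c_1|}$ and $2^{|c_2|}$. Let $\varepsilon=2^{-\beta}$, where $\beta$ is an integer and $\varepsilon\Lambda\le1/4$.

Let $L\ge4$ be a power of two, and put $I=\log(|\Z|L)$. Set $\zeta=0$ in the moment case and $\zeta=1/(L\log L)$ in the error case. We take $L$ so large that
\begin{align}
\varepsilon2^{-\rho I}(1+\zeta L^\rho)+3\Lambda L^{-2\rho}&\le\varepsilon2^{-\rho I+\gamma},\label{L1}\\
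5L^{-3\rho}&\le(\varepsilon2^{-\rho I})^2,\label{L2}\\
(1+t_0)\log\log L&\le\gamma\log L.\label{L3}
\end{align}

The key letter is $\bar x=(x,d_1,d_2)$ and the state letter is $\bar x^*=(x^*,d_1^*,d_2^*)$, both in $\X\times[L]^2$. As before, $x$ and $x^*$ are the cores. The channel selects one of five modes, and outputs the name of the mode together with the following data.
\[
\begin{array}{c|c|l}
\text{mode}&\text{probability}&\text{data}\\\hline
1&\varepsilon2^{c_1}&z(x),\ d_1,\ \bar x^*\\
1^\circ&\zeta\varepsilon2^{c_1}&z(x),\ \bar x^*\\
2&\varepsilon2^{c_2}&\bar x,\ z(x^*),\ d_1^*\\
2^\circ&\zeta\varepsilon2^{c_2}&\bar x,\ z(x^*)\\
0&\text{the remainder}&\bar x,\ \bar x^*
\end{array}
\]
This channel $W$ is rational and can be computed from the instance.

In the error case we use the rate $I-1$. It exceeds $\log|\Z|$, so two keys have the same base string. They cannot be distinguished when every mode is $1^\circ$, and hence $E(I-1;W)$ is finite.

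\subsection{The direct part}

\begin{proposition}
\label{high}
Let the instance be high. Then $R_\rho(W)\ge I+(\beta-\gamma)/\rho$ in the moment case, and $E(I-1;W)\ge\beta+1-\gamma$ in the error case.
\end{proposition}

\begin{proof}
Take $n,A,B$ from Proposition \ref{direct}. Let the key core be uniform on $A$, the state core uniform on $B$, and all $d$-components uniform, all independently. The sums of $c_1$ and $c_2$ over the block are then never positive.

To bound $F_1$, fix the state string and a string of modes. Suppose that $k$ of the modes are $1^\circ$ and that $l$ of them lie in $\{0,2,2^\circ\}$. For every key string in the support, this string of modes has probability at most
\[
\bar w=\varepsilon^{n-l}\Lambda^l\zeta^k .
\]
Given the modes and the state, the output is a function of the key string. It takes any one value with probability at most
\[
\bar p=2\cdot2^{-I(n-l)}L^{k-2l},
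\]
where the factor 2 accounts for $|A|\ge|B|/2$. These probabilities sum to 1, so the outputs with this string of modes contribute at most $\bar w\bar p^{\rho}$ to $F_1$. Summing over strings of modes and using (\ref{L1}), we get
\[
F_1\le2^\rho\big[\varepsilon2^{-\rho I}(1+\zeta L^\rho)+3\Lambda L^{-2\rho}\big]^n
\le2^\rho\,2^{-n(\beta+\rho I-\gamma)} .
\]
The same bound holds for $F_2$.

For $F_3$, note that modes $0,1,2$ reveal at least three of the four $d$-components. Modes $1^\circ,2^\circ$ reveal two, and have probability at most $\zeta\le L^{-\rho}$. The same argument and (\ref{L2}) give
\[
F_3\le(5L^{-3\rho})^n\le2^{-2n(\beta+\rho I)} .
\]
Now apply (\ref{multi}) or (\ref{union}), and let $n$ tend to infinity.
\end{proof}

\subsection{The converse}

\begin{proposition}
\label{low}
Let the instance be low. Then $R_\rho(W)\le I+(\beta-2\gamma)/\rho$ in the moment case, and $E(I-1;W)\le\beta+1-2\gamma$ in the error case.
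\end{proposition}

\begin{proof}
Suppose otherwise. Then there are codes of arbitrarily large length $n$ with the following property, for a uniform key and state. In the moment case, by Proposition \ref{formula}, the rate is $R=I+(\beta-2\gamma)/\rho$ and $\E[G^\rho]$ is bounded. In the error case the rate is $R=I-1$ and $\Pr\{G>1\}\le2^{-n(\beta+1-2\gamma)}$.

Discard every key whose core is used by fewer than $M/(2|\X|^n)$ keys, and do the same for states. At least half of each remain. The function $D$ takes at most $\Delta n+1$ values on $\X^n$. Of the remaining keys, retain those on whose cores it takes its most frequent value, say $nD_0$.

Let $A$ and $B$ be the sets of cores of the retained keys and states. Define $\delta_1,\delta_2\ge0$ by
\[
|z(A)|=|\Z|^n2^{-n\delta_1},\qquad|z(B)|=|\Z|^n2^{-n\delta_2}.
\]

We first prove a counting bound. Let $j\in\{1,2\}$ and $t\in[0,t_0]$. Let $\mathcal P$ be a set of at least $M^22^{-nt}$ retained pairs on which $c_j\ge nc$, where $c$ is a real number. We claim that, for all large $n$ and uniformly in these choices,
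\begin{equation}
\label{count}
c+\rho\min\{\delta_j,1\}\le(1+\rho)t+4\gamma .
\end{equation}
Assign to each pair in $\mathcal P$ the output that it produces when the first $k$ modes are $j^\circ$ and the others are $j$. The pair produces this output with probability at least $\varepsilon^n2^{nc}\zeta^k$. The number $K$ of distinct outputs so assigned is at most $M2^{n(I-\delta_j)}L^{-k}$. Thus
\begin{equation}
\label{ratio}
|\mathcal P|/K\ge2^{n(R-I+\delta_j-t)}L^k .
\end{equation}

In the moment case take $k=0$. If $m$ pairs share an output, the $\rho$th powers of their positions in the list sum to at least $m^{1+\rho}/(1+\rho)$. By convexity and (\ref{ratio}),
\[
(1+\rho)\E[G^\rho]\ge\frac{|\mathcal P|}{M^2}\,\varepsilon^n2^{nc}\Big(\frac{|\mathcal P|}{K}\Big)^\rho
\ge2^{n(c+\rho\delta_j-(1+\rho)t-2\gamma)} .
\]
The left side is bounded, and (\ref{count}) follows.

In the error case let $k\ge0$ be the least integer that makes the right side of (\ref{ratio}) at least 2. Then
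\[
k\log L\le n\big(1+t-\min\{\delta_j,1\}\big)+1+\log L .
\]
By (\ref{L3}), $k\log\log L\le\gamma n+O(1)$, and in particular $k\le n$ for large $n$. Only one pair is guessed first at each output, so at least half of the pairs in $\mathcal P$ are not guessed first at their assigned outputs. Hence
\[
\Pr\{G>1\}\ge\tfrac12\,2^{-nt}\varepsilon^n2^{nc}\zeta^k
\ge2^{n(c+\min\{\delta_j,1\}-2t-\beta-1-\gamma)-O(1)} .
\]
Comparison with the assumed upper bound proves (\ref{count}) in this case too.

We use (\ref{count}) twice. First let $\mathcal P$ consist of all retained pairs with given cores $(x,x^*)\in A\times B$. We may take $t=t_0$. The cases $j=1,2$ together give $\lambda|b(x,x^*)|\le((1+\rho)t_0+2)n$, and so
\begin{equation}
\label{flat}
|b|\le\delta n/2\quad\text{on }A\times B .
\end{equation}

Next let $\mu$ be a median of $b$ over the retained pairs. Apply (\ref{count}) with $j=1$ to the pairs with $b\ge\mu$, and with $j=2$ to those with $b\le\mu$. In both applications $t=O((\log n)/n)$. When the two inequalities are added, the terms in $\mu$ cancel. For large $n$ we obtain
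\begin{equation}
\label{sum}
2\eta(\tau-D_0)+\rho\min\{\delta_1,1\}+\rho\min\{\delta_2,1\}\le9\gamma .
\end{equation}
In particular $\rho\min\{\delta_j,1\}\le3\eta\le\rho\delta$, so that $\delta_1,\delta_2\le\delta$.

Choose $X\in A$ and $X^*\in B$ with base strings uniform on $z(A)$ and $z(B)$. They satisfy (\ref{hyp1}), and by (\ref{flat}) they satisfy (\ref{hyp2}). Theorem \ref{rigid} gives $D_0\le\tau-\theta/2$. Then (\ref{sum}) implies $\eta\theta\le9\gamma$, contrary to the choice of $\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{main1} and of part 2) of Theorem \ref{main2}}

\begin{proof}
Propositions \ref{high} and \ref{low} leave a computable gap between high and low instances. It equals $\gamma/\rho$ in the moment case and $\gamma$ in the error case.

A code of length $n$ and rate $mR$ for the product channel $W^m$ is a code of length $mn$ and rate $R$ for $W$. The direct bounds hold along all large multiples of $N$, and the converse bounds hold for all large lengths. Replacing $W$ by $W^m$ therefore multiplies both bounds by $m$. Choose $m$ so that the gap is at least three bits. An approximation to within one bit would then separate high instances from low ones, contradicting Theorem \ref{AL}.
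\end{proof}

\section{Concluding remarks}
\label{conclusion}

The gain from pairing coordinates can be seen in a small example. Let the output be the integer sum of two bits, and let $\rho=1$, so that $F_3$ is the collision probability of the output. Uniform inputs give $F_3=9/64$ for $n=2$. Now keep every bit unbiased, but let the two key bits agree with probability $2/3$ and the two state bits with probability $1/3$. Then $F_3=5/36$, which is smaller. In our channels several pairings of this kind interact, and deciding which interactions can be realized is the problem of Theorem \ref{AL}.

For a single known channel, guessing moments have a single-letter description. For any given uncertainty set, the min-sup redundancy is described by its $L_\alpha$-radius. What cannot be computed is the best performance over all sets of keys and state sequences.

Two questions are not settled here. Our alphabets grow with the instance, so we do not obtain one fixed channel whose cutoff rate is a noncomputable number. Also, Section \ref{two} uses one channel for the entropy condition and another for the constraint on pairs. We do not know whether a single channel can impose both, which would extend Theorem \ref{main2} to the reliability function of an ordinary discrete memoryless channel.

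\end{document}
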